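# Luttinger surgery as the obstruction to finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed braid can bound infinitely many non-isotopic pieces of complex plane curve. There are also infinitely many Lefschetz fibrations with a given fiber, base, and number of singular fibers, so the finiteness theorem of Parshin and Arakelov fails for symplectic manifolds. I show that these failures have a single cause: in each case there are only finitely many examples up to Luttinger surgery and deformation. The same holds for the minimal fillings of a planar contact manifold, and for braided cuspidal curves of a given degree in $\mathbb{CP}^2$. All of this follows from a finiteness theorem for surface bundles over a surface with prescribed boundary, which puts no restriction on the monodromy.

## 1. A brief history of finiteness

A braid $\beta\in B_n$ is *quasipositive* if it is a product of conjugates of the standard generator $\sigma_1$. Rudolph [26] showed that every such factorization describes a piece of complex plane curve in a bidisk, bounded by the closed braid $\widehat\beta$. In [27] he deduced from the work of Kronheimer and Mrowka [15] that these pieces have the greatest Euler characteristic of any smooth surface with that boundary. He also asked whether every link cut out of $S^3$ by a complex curve is quasipositive, and Boileau and Orevkov [8] proved that it is. This settles which links bound complex curves, and what Euler characteristic the curves have. It leaves open how many curves there are.

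In algebraic geometry such questions have finite answers. By Parshin [25] and Arakelov [1], a compact Riemann surface carries only finitely many non-isotrivial families of curves of genus $g\ge2$ with singular fibers over a given finite set. Monodromy factorizations behave differently. Moishezon [20] found infinitely many symplectic plane curves with the same degree and the same numbers of nodes and cusps. Ozbagci and Stipsicz [24] and Smith [29] found infinitely many genus 2 Lefschetz fibrations with the same number of singular fibers. A 3-braid has finitely many quasipositive factorizations up to Hurwitz equivalence (Orevkov [22]), but Baykur and Van Horn-Morris [7] found 4-braids which bound infinitely many complex annuli. Recently Baykur [6] found planar contact manifolds with infinitely many Stein fillings.

Such families are typically made by conjugating part of a factorization. Auroux, Donaldson, and Katzarkov [3] recognized this operation as Luttinger surgery [17] on a Lagrangian torus, and raised the question of how far that surgery accounts for the variety of symplectic curves and 4-manifolds. Auroux [2] asked whether partial conjugations connect all pencils with the same numerical invariants; Baykur [5] showed that they do not. The closest finiteness theorems are those of Bowditch [10], for atoroidal surface bundles, and Dahmani and Fujiwara [12]. They concern pseudo-Anosov monodromy, whereas the factorizations above consist of reducible elements.

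In §3 I prove that the surface bundles over a given surface, with given boundary, fall into finitely many classes under two cut-and-paste operations, which I call *twists*. Section 2 defines these and proves two lemmas about curve graphs. In §4 I show that twists are composed of Luttinger surgeries. This gives a symplectic Parshin–Arakelov theorem and the finiteness of the complex curves bounded by a braid, both up to surgery. Section 5 treats closed plane curves.

**Remarks.** (1) The proof descends through subsurfaces in the manner of Masur and Minsky [19]. Lemma 1 is a variant of an isoperimetric inequality of Webb [31], and like it is proved by tightening. Lemma 2 adapts the bicorn curves of Przytycki and Sisto [33]. The minimal graph in Lemma 3 goes back to Ol'shanskii [21]. Sela [28] has developed a general approach to homomorphisms into groups with a hierarchical structure of this kind.

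(2) The argument gives no estimate of the number of classes. It does not show that any two symplectic 4-manifolds with the same characteristic numbers are related by Luttinger surgeries, and it does not solve the symplectic isotopy problem.

## 2. Sheets, twists, and curves

### Bundles and twists

Let $S$ be a compact connected oriented surface with finitely many marked interior points. Write $S^\circ$ for its interior with the marked points removed, and assume $\chi(S^\circ)<0$. If $S^\circ$ has genus $g$ and $p$ ends, put $\xi(S)=3g-3+p$. A *curve* is an isotopy class of essential, non-peripheral simple closed curves in $S^\circ$. A *subsurface* $W\subset\operatorname{int}S$ is compact and connected, none of its boundary circles bounds a disk with at most one marked point, and either $\xi(W)\ge1$ or $W$ is an unmarked annulus.

The structure group of an *$S$-bundle* consists of the orientation-preserving diffeomorphisms which permute the marked points and are the identity near $\partial S$. Its components are contractible [14], so an $S$-bundle is determined by its monodromy in $\operatorname{Mod}(S)$. Let $X\to B$ be an $S$-bundle over a compact connected oriented surface with $\partial B\ne\emptyset$.

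**Definitions.** A *sheet* in $X$ consists of

- a compact connected surface $Z$, immersed in $\operatorname{int}B$;
- a bundle $Y\to Z$ with fiber $W$, whose structure group need not fix $\partial W$;
- an embedding $Y\to X$ over the immersion, taking the fibers of $Y$ to subsurfaces, no two of which are isotopic in one fiber of $X$.

The boundary circles of the fibers of $Y$ form an oriented circle bundle over a finite covering $\widehat Z$ of $Z$. Since $\partial Z\neq\emptyset$, it can be identified with $\widehat Z\times S^1$.

Suppose that $c\subset\operatorname{int}Z$ is a simple closed curve, and that $Y|_c$ is the mapping torus of a diffeomorphism $g$ of $W$ of finite order. Let $H_g$ be the group of diffeomorphisms of $W$ which commute with $g$ and are the identity near $\partial W$, near the marked points, and near the points with nontrivial stabilizer in $\langle g\rangle$. A *vertical twist* cuts $X$ along $Y|_c$ and reglues by an element of $H_g$ in each fiber.

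Suppose that $f$ is a diffeomorphism of $Z$ which is the identity near $\partial Z$, and which has a lift $\widehat f$ to $\widehat Z$ that is the identity near $\partial\widehat Z$. A *horizontal twist* removes $Y$ and glues it back by $\widehat f\times\mathrm{id}$ along $\widehat Z\times S^1$. The projection $Y\to Z$ is composed with $f$.

Either twist produces a new $S$-bundle over $B$. It changes nothing outside $Y$ or near $\partial B$, and it can be undone by another twist.

**Examples.** If $Z$ is embedded, $c$ separates $B$, and $W$ is an annulus, a vertical twist conjugates the monodromy on one side of $c$ by a power of a Dehn twist. If $W$ is all of $S$, a horizontal twist is a change of coordinates in the base, such as a Hurwitz move. For smaller $W$, it applies such a change to the $W$ part of the monodromy and leaves the rest alone.

### The curve graph

Let $\xi(W)\ge1$. The *curve graph* $\mathcal C(W)$ has the curves of $W$ as vertices. Edges join disjoint curves, or minimally intersecting ones when $\xi(W)=1$; in that case $\mathcal C(W)$ is the Farey graph. Write $d$ for distance and $i$ for intersection number. For a subsurface $Q$, write $\pi_Q$ for the subsurface projection [19]. I use the following facts.

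(a) $\mathcal C(W)$ is $\delta$-hyperbolic [18].

(b) The action of $\operatorname{Mod}(W^\circ)$ is acylindrical: for each $r$ there are $R_0$ and $K$ such that, given two vertices at distance at least $R_0$, at most $K$ elements move both by at most $r$ ([9]; for the Farey graph, [23, §5]).

(c) The projection $\pi_Q(a)$ is nonempty exactly when $a$ cuts $Q$. The projection of a multicurve has diameter at most 3 [19].

(d) For each $M$ there is an $N$ such that $i(a,b)\le N$ whenever $d(a,b)\le M$ and $\pi_Q(a)\cup\pi_Q(b)$ has diameter at most $M$ for all proper $Q$ ([11], [30, Theorem 2.10]).

A set of curves is *$N$-bounded* if it has at most $N$ members and their intersection numbers are at most $N$. There are finitely many $N$-bounded sets up to homeomorphism.

An *$N$-labeled triangulation* of the base of a $W$-bundle has at most $N$ triangles, and has a curve in the fiber over each vertex. After transport along an edge, the curves at its two ends must have intersection number at most $N$. Loops and multiple edges are allowed.

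**Lemma 1.** *For each $L$ there is an $N$ with the following property. A cyclic sequence of at most $L$ curves in $W$, with consecutive intersection numbers at most $L$, is the boundary of an $N$-labeled disk.*

*Proof.* Pairs with $i\le L$ lie in finitely many orbits, so each is joined by an edge path whose vertices form a bounded set. It therefore suffices to fill a closed edge path $c_1,\dots,c_\ell$, and I use induction on $\ell$. In the Farey graph such a path either splits at a repeated vertex or bounds a polygon of $\ell-2$ triangles. So let $\xi(W)\ge2$.

For a set $A$ of curves, let $A^\perp$ be the set of curves having intersection number zero with every member of $A$. Start with $A_j=\{c_j\}$, and for $j=1,\dots,\ell$ in turn replace $A_j$ by $(A_{j-1}\cup A_{j+1})^\perp$. The sets only grow, and $A_j\subset A_{j\pm1}^\perp$ throughout. Hence at the end $A_j=(A_{j-1}\cup A_{j+1})^\perp$ for every $j$.

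Let $m_j$ be the multicurve formed by the essential boundary of the part of $W$ filled by $A_{j-1}\cup A_{j+1}$. It is nonempty and contained in $A_j\cap A_j^\perp$. A curve disjoint from $m_j$ lies outside or inside that part, so it belongs to $A_j$ or to $A_j^\perp$. Consequently:

$$\text{a curve disjoint from }m_{j-1}\text{ and }m_{j+1}\text{ is disjoint from }m_j.\tag{$*$}$$

Indeed, either the curve belongs to one of $A_{j\pm1}$, or it belongs to $A_{j-1}^\perp\cap A_{j+1}^\perp=A_j$.

Choose $c_j'\in m_j$. It is disjoint from $c_j$, $c_{j\pm1}$, and $c'_{j\pm1}$, so the two loops cobound a labeled annulus of $2\ell$ triangles. Suppose that some curve $y$ is disjoint from $m_j$ and $m_k$, where $j$ and $k$ are at cyclic distance at least 3. Then the path $c_j',y,c_k'$ splits the new loop into two shorter ones, and induction applies.

Suppose there is no such $y$, and let $Q$ be a proper subsurface. By $(*)$, every maximal run of indices $j$ for which $m_j$ cuts $Q$ has length at least 2. If there were two runs, the indices on either side of one of them would be at cyclic distance at least 3, and a curve in $Q$ would serve as $y$. So there is at most one run. By (c), the projections to $Q$ of all the $c_j'$ together have diameter at most $3\ell$. By (d), the $c_j'$ form a bounded set, and the loop can be coned off with $c_1'$. ∎

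**Lemma 2.** *Let $g$ be an orientation-preserving diffeomorphism of $W$ of finite order, and let $D>0$. The curves $x$ with $d(x,gx)\le D$ lie within bounded distance of finitely many $H_g$-orbits.*

*Proof.* Give $W^\circ$ a complete $g$-invariant hyperbolic metric of finite area, and represent curves by geodesics.

Suppose that arcs $\alpha,\beta$ of two distinct simple closed geodesics meet at least three times. Then $\alpha\cup\beta$ does not lie in a disk. Nor does it lie in a once-punctured disk. To see this, normalize the parabolic to $z\mapsto z+1$. Simple closed geodesics lift to semicircles of diameter less than 1, and one such semicircle crosses at most two translates of another. Since $\xi(W)\ge1$, it follows that a regular neighborhood of $\alpha\cup\beta$ contains a curve.

Given an arc $\beta\subset x$, define a curve $p(y)$ for each curve $y$ as follows. If $y=x$, or $y$ meets $\beta$ at most twice, put $p(y)=y$. Otherwise choose an arc $\alpha\subset y$ meeting $\beta$ exactly three times, and let $p(y)$ be a curve that runs along $\alpha\cup\beta$ a bounded number of times. This is possible because there are finitely many such embedded graphs up to homeomorphism. If $y$ and $y'$ are equal or adjacent, the arcs and curves defining $p(y)$ and $p(y')$ have boundedly many crossings. So $i(p(y),p(y'))$ is bounded, whatever the choices. Thus $p$ is coarsely Lipschitz, with a constant depending only on $W$.

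Now let $\beta$ grow from a point of $x$, and stop when it first meets some $g^k\beta$, with $g^kx\ne x$, at least three times. At that moment, translates of $\beta$ on different geodesics meet at most four times. Take $u=p(g^kx)$, using an arc $\alpha\subset g^k\beta$. Since $p(x)=x$ and $d(x,g^kx)\le kD$, the distance $d(x,u)$ is bounded. If the growth never stops, take $u=x$.

In either case $u$ runs boundedly often along a $g$-invariant graph with boundedly many edges. The images of these graphs in the orbifold $W^\circ/\langle g\rangle$ are finite in number up to its mapping class group. The group $H_g$ maps onto a subgroup of finite index in that group. So the curves $u$ lie in finitely many $H_g$-orbits. ∎

## 3. The Finiteness Theorem

**Finiteness Theorem.** *Fix $S$, a compact connected oriented surface $B$ with $\partial B\neq\emptyset$, and an $S$-bundle over $\partial B$. Up to isomorphism relative to the boundary, the extensions of this bundle over $B$ fall into finitely many classes under twists.*

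The first step is to control a single sheet.

**Lemma 3.** *Let $Y\to Z$ be a sheet with fiber $W$, where $\xi(W)\ge1$. Let $V\subset\partial Z$ be a finite set meeting each component. Over each $v\in V$ let a curve $c_v$ of $W$ be given, consecutive ones having intersection number at most $L$. Then, after vertical twists in $Y$, the $c_v$ extend to an $N$-labeled triangulation of $Z$ with boundary vertex set $V$, where $N$ depends only on $W,Z,V,L$.*

*Proof.* A *spine* is a graph $\Theta\subset Z$ which contains $\partial Z$, has boundary vertex set $V$, has interior vertices of valence at least 3, and has an open disk as its complement. It comes with a curve over each vertex, equal to $c_v$ at $v\in V$. The number of edges is bounded. The *length* of an edge is the distance between the curves at its ends.

Minimize the total length over all spines and all bundles obtainable by vertical twists. I claim that every edge then has bounded length. This suffices, for one can replace the interior edges by geodesic paths and fill the complementary disk by Lemma 1.

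Cut $Z$ along $\Theta$ to get a polygon $P$, and trivialize $Y$ over $P$. Choose a geodesic for each edge of $\Theta$, so that $\partial P$ maps to a geodesic polygon in $\mathcal C(W)$. Divide this polygon by diagonals, and compose the tripod identifications in the resulting thin triangles. This cuts $\partial P$ into boundedly many intervals and matches them in pairs. The matchings are isometries which reverse the direction of $\partial P$ and move points by at most a constant $\kappa$. Matched intervals lie on different sides of $P$.

If the claim fails, there are matched segments $s,s'\colon[0,R]\to\mathcal C(W)$ with $R$ arbitrarily large. They lie on interior edges, since the boundary edges are short. Let $e$ be the edge containing $s$.

Take a piece $u$ of length $\kappa+1$ in the middle of $s$. Let $u'$ be the matching piece of $s'$, and let $\bar u\subset\partial P$ be the other copy of $u$. Two chords of $P$, each of length at most $\kappa$, join the ends of $u$ to those of $u'$. If $\bar u$ missed $u'$, one of the chords would separate $u$ from $\bar u$. We could then add that chord to $\Theta$, delete $u$, and tidy up the vertices of valence 1 and 2, obtaining a shorter spine.

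So $\bar u$ meets $u'$, and $s'$ lies on the other copy of $e$. The two copies run in opposite directions along $\partial P$, because $Z$ is oriented. Hence the element $g\in\operatorname{Mod}(W^\circ)$ which pairs them satisfies

$$d(s(t),gs(t))\le2\kappa+1\qquad(\kappa+1\le t\le R-\kappa-1).$$

Up to inversion, $g$ is the monodromy along a simple closed curve $c$ which crosses $\Theta$ once, in $e$.

Let $x$ and $y$ be the ends of the geodesic for $e$. Applying a power of the Dehn twist about $c$ to $\Theta$ changes the length of $e$ to $d(x,hy)$, where $h$ is any chosen power of $g$. No other length changes. If $g$ has finite order, realize it by a diffeomorphism of finite order; then a vertical twist along $c$ does the same for any $h\in H_g$. By minimality and the triangle inequality, every such $h$ satisfies

$$d(hs(t),s(t'))\ge|t-t'|\qquad\text{for all }t,t'.\tag{$**$}$$

Let $R_0$ and $K$ be given by (b) for $r=4\delta$. For $0\le k\le K$, the element $g^k$ moves the points of $s$ by a bounded amount. So if $t$ is far from the ends of $[0,R]$, the point $g^ks(t)$ is within $2\delta$ of some $s(t')$. By $(**)$, it is within $4\delta$ of $s(t)$. Apply this at two parameters $R_0$ apart. Two of $1,g,\dots,g^K$ must coincide, so $g$ has finite order.

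There are finitely many conjugacy classes of such $g$. By Lemma 2, the points $s(t)$ lie within a bounded distance $D'$ of boundedly many $H_g$-orbits. For large $R$, two of them with $|t-t'|>2D'$ lie near the same orbit. This contradicts $(**)$. ∎

*Proof of the Finiteness Theorem.* Suppose that $X_1,X_2,\dots$ are pairwise inequivalent extensions. I shall freely pass to subsequences and apply twists. "Bounded" will mean bounded independently of the index.

**Step 1: systems of curves.** A *system* consists of a triangulation of $B$, the same for all the $X_k$, and, in each $X_k$, a finite set $A(\sigma)$ of curves in the fiber over each closed triangle $\sigma$. For $b\in B$, let $A(b)$ be the union of the $A(\sigma)$ with $b\in\sigma$, viewed in the fiber over $b$. I require that

1. the sets $A(b)$ are bounded;
2. for $b\in\partial B$, the set $A(b)$ contains a set that fills $S$ and does not depend on $k$.

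A system exists. Identify all the bundles over a collar of $\partial B$, put fixed filling sets on the triangles that meet $\partial B$, and put the empty set on the others.

A *gap* of a set $A$ is a component $W$, with $\xi(W)\ge1$, of the complement of the part of $S$ filled by $A$. The *level* of a system is the largest value of $\xi(W)$ for a gap $W$ of any $A(\sigma)$, or 0 if there are no gaps.

**Step 2: lowering the level.** Suppose the level is $j\ge1$. For each $k$, let
$$U=\{(b,W): W\text{ is a gap of }A(b),\ \xi(W)=j\}.$$
If $b'$ is near $b$, then $A(b')\subset A(b)$. Since $j$ is maximal, a gap of complexity $j$ at $b$ is still a gap at $b'$. So $U$ is a surface, $U\to\operatorname{int}B$ is a local homeomorphism, and $U$ is a union of boundedly many open simplices. After passing to a subsequence, $U$ and the types of the gaps do not depend on $k$.

Take a high barycentric subdivision of $B$. Then the closed star of each new vertex lies in the open star of an old vertex. Moreover, the new triangles of $U$ that are relatively compact in $U$ form a compact surface. Each component $Z$ of this surface is the base of a sheet. To see this, choose a smooth family of hyperbolic metrics on the fibers, realize the gaps with geodesic boundary, and shrink them slightly. These sheets are disjoint from each other and from the curves of the system.

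Call the other new triangles $(\tau,W)$ of $U$ *outer*. An outer triangle $\tau$ contains a point $b$ such that $A(b)$ cuts $W$. Assign to $(\tau,W)$ one curve of $\pi_W(A(b))$. All the curves so assigned near a point of $B$ come from a single bounded set $A(v)$, by projecting its members to gaps of its subsets. Together with $A(v)$, they therefore form a bounded set.

Let $V$ be the set of midpoints of the edges of $\partial Z$. For $v\in V$, let $c_v$ be the curve of the adjacent outer triangle. By Lemma 3, after vertical twists, these curves extend to a boundedly labeled triangulation $\mathcal T_k$ of $Z$.

We may assume that the covering $\widehat Z$ does not depend on $k$. The diffeomorphisms allowed in horizontal twists form a subgroup of finite index in $\operatorname{Mod}(Z,\partial Z)$, so the $\mathcal T_k$ lie in finitely many orbits of that subgroup. After passing to a subsequence and applying horizontal twists, all the $\mathcal T_k$ are therefore one triangulation $\mathcal T$. Do this for every sheet. The twists take place inside the sheets and away from $\partial Z$, so they affect neither the old system nor the curves on the outer triangles.

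Assign to each triangle of the barycentric subdivision of $\mathcal T$ the curve at its original vertex. Choose this subdivision so that each edge of $\partial Z$ receives the curve $c_v$ of its midpoint. Now take a triangulation of $B$ which refines all the subdivisions made so far. Give each of its triangles the old set $A(\sigma)$, together with the curve just assigned in each gap of complexity $j$. All the gaps of the resulting sets have complexity less than $j$.

It remains to check condition 1 at a point $b$. If $(b,W)\in U$, the new curves in $W$ near $b$ come either from one triangle of $\mathcal T$ or from outer triangles, so they form a bounded set. They are disjoint from all the other curves near $b$. This is because $W$ is a gap of every adjacent $A(\sigma)$, and distinct gaps of one set are disjoint. Any remaining new curves near $b$ belong to outer triangles, and these form a bounded set together with $A(b)$.

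Thus the level has been lowered, and by repetition we may assume it is 0.

**Step 3: level zero.** For a set $A$ without gaps, let $A^\perp$ now consist of the curves disjoint from $A$, together with the components of $\partial S$. Its members are pairwise disjoint. The squares of the Dehn twists about them freely generate an abelian group $T(A)$, which has finite index in the stabilizer of $A$.

Identify the fiber over each vertex $v$ with $S$, so that $A(v)$ belongs to a fixed finite list. At boundary vertices use fixed identifications, which is possible by conditions 1 and 2. After passing to a subsequence, each $A(\sigma)$, as seen from each vertex of $\sigma$, does not depend on $k$.

For an oriented edge $e$, let $g_e^k\in\operatorname{Mod}(S)$ be the transition map of $X_k$, and let $A(e)$ be the value of $A(b)$ on the interior of $e$. Then $g_e^k(g_e^1)^{-1}$ stabilizes $A(e)$. After passing to a further subsequence and renumbering, it lies in $T(A(e))$. In particular, writing $t_a$ for the Dehn twist about $a$,

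$$g_e^2=\Bigl(\prod_{a\in A(e)^\perp}t_a^{\,2n(e,a)}\Bigr)g_e^1 .$$

Here $n(e,a)=0$ on boundary edges. Put $n(e,a)=0$ also when $a\notin A(e)^\perp$.

For each edge $e$ of a triangle $\sigma$, we have $A(e)^\perp\subset A(\sigma)^\perp$. Comparing the cocycle relations of $X_1$ and $X_2$ in the abelian group $T(A(\sigma))$ gives
$$\sum_{e\subset\partial\sigma}n(e,a)=0\qquad\text{for each }a\in A(\sigma)^\perp .$$

As in Step 2, the pairs $(b,a)$ with $b\in\operatorname{int}B$ and $a\in A(b)^\perp$ form a surface immersed in $B$. Mark $|n(e,a)|$ co-oriented points on each of its edges $(e,a)$, and join them by disjoint co-oriented arcs in its triangles. The result is a finite union of simple closed curves.

A neighborhood of each of these is the base of a sheet in $X_1$ whose fiber is an annulus about $a$. Its monodromy can be taken to be the identity, or an involution exchanging the boundary circles. In either case $t_a^{\pm2}$ is represented in $H_g$, by twists about two curves parallel to the core. The corresponding vertical twists change every $g_e^1$ into $g_e^2$. So $X_1$ is equivalent to $X_2$, a contradiction. ∎

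## 4. Finiteness results

### Twists are Luttinger surgeries

**Definitions.** A *singular fibration* is a map $\pi\colon X\to\bar B$ to a compact connected oriented surface, together with a possibly singular or empty surface $\Sigma\subset X$. Away from finitely many interior fibers it is an $S$-bundle, and $\Sigma$ is swept out by the marked points. Each exceptional fiber fails to be locally trivial at just one *special point*. There we are given orientation-preserving complex coordinates in which one of the following holds.

- $\pi(z,w)=zw$ and $\Sigma$ is absent. The vanishing cycle must not bound a disk with at most one marked point.
- $\pi(z,w)=z$ and $\Sigma=\{w^2=z^k\}$, with $1\le k\le3$.

A symplectic form is *compatible* if it induces the given orientation, tames the complex structure at the special points, and is positive on the fibers, on $\Sigma$, and on the horizontal surfaces $\{\mathrm{pt}\}\times\bar B\subset\partial S\times\bar B$. A *deformation* is a path of symplectic forms which stay positive on $\Sigma$, on those horizontal surfaces, and on the fibers near $\partial X$. Any two compatible forms are joined by a deformation: add a large multiple of an area form pulled back from $\bar B$, and interpolate linearly.

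Let $T$ be a Lagrangian torus in $\operatorname{int}X\setminus\Sigma$. A neighborhood $T^2\times D^2$ of $T$ has a Hamiltonian torus action with moment map the projection to $D^2$. Cut along $T^2\times I$, where $I\subset\operatorname{int}D^2$ is a segment, and reglue by a *shear*
$$(\theta,s)\mapsto(\theta+\lambda(s)v,\,s).$$
Here $v\in\mathbb Z^2$, and $\lambda$ rises from 0 to 1. The new torus bundle over $D^2$ carries invariant symplectic forms which have the same moment map and agree with the old form near the boundary. They form a convex set. This operation is *Luttinger surgery* [17, 3], considered up to deformation.

**Lemma 4.** *If two singular fibrations differ by a twist away from the singular fibers, then their compatible forms differ by Luttinger surgeries and deformations.*

*Proof.* Let $N$ be the hypersurface along which the twist reglues, namely $Y|_c$ or $\widehat Z\times S^1$. Near $N$ the fibration is a product, or the quotient of a product by $g$. I first construct a compatible form which is *flat* near $N$. This means that there it is the sum of an area form from the base and a fixed area form from the fiber. The latter is to be invariant under $g$ in the vertical case, and under rotation of $S^1$ in the horizontal case.

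Let $\mathcal L$ be the relative canonical bundle, tensored with the line bundle dual to $\Sigma$. It has positive degree on every closed component of every fiber. Consider unitary connections on $\mathcal L$ whose curvature form $\eta$ is positive on the fibers and tames the complex structure at the special points. These exist over a neighborhood of each point of $\bar B$. For a singular fiber, this is the local step in Gompf's construction [16, Theorem 10.2.18]. They can be patched by a partition of unity on $\bar B$, which does not disturb positivity on the fibers.

It therefore suffices to choose the local connections to equal one fixed, invariant model near $N$. Along a boundary circle of $W$, the tangent direction trivializes $\mathcal L$. A region $Q$ of a fiber bounded by such circles has relative degree $-\chi(Q^\circ)$. Choose the holonomy of the model around these circles so as to move a small amount of curvature out of $W$, or into $W$ if $W$ is an annulus. Then each region cut out by the circles either meets $\partial S$ or has positive total curvature. So the model extends over the fiber with positive curvature. The resulting form $\eta$, plus a large area form from the base, is a compatible form $\omega$ which is flat near $N$.

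By Moser's theorem, we may assume that the map $h\in H_g$, or the map $f$, preserves area. The regluing map $\varphi$ then extends as a product to a symplectomorphism near $N$. So $\omega$ induces a compatible form on the twisted fibration.

A neighborhood $N\times(-\varepsilon,\varepsilon)$ has a Hamiltonian circle action without fixed points, whose moment map $r$ is the second coordinate. The action rotates along $c$ in the vertical case, and along $S^1$ in the horizontal case. The map $\varphi$ is equivariant, and it is the identity near $\partial N$, near $\Sigma$, and near the exceptional orbits.

The map induced by $\varphi$ on the orbit space is isotopic to a product of Dehn twists, and each of these lifts to a shear along an invariant torus. What remains is a gauge transformation, given by a circle-valued function. This is homotopic to a product of shears along the tori over a dual multicurve. So $\varphi$ is equivariantly isotopic to a product of shears along invariant tori, and all these tori are Lagrangian.

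Perform the corresponding Luttinger surgeries, equivariantly, at successive levels of $r$. The result is diffeomorphic to the manifold reglued by $\varphi$. The diffeomorphism can be taken equivariant, $r$-preserving, and equal to the identity near $\Sigma$ and outside a compact part of the neighborhood.

In that neighborhood, both symplectic forms are invariant and have moment map $r$. A closed invariant form with moment map $r$ is symplectic, with the given orientation, exactly when it is positive on the quotients of the level sets of $r$. This is a convex condition, so the two forms are joined by a deformation. ∎

**Theorem.** *Fix $S$, $\bar B$, an $S$-bundle over $\partial\bar B$, and an integer $k$. The singular fibrations with this boundary and at most $k$ singular fibers fall into finitely many classes under twists. With their compatible forms, they fall into finitely many classes under Luttinger surgery and deformation.*

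*Proof.* Up to homeomorphism there are finitely many vanishing cycles, and finitely many arcs joining two marked points. So there are finitely many models for a neighborhood of a singular fiber. Remove such neighborhoods, identifying each with its model, and remove a neighborhood of one smooth fiber as well. What is left extends one of finitely many bundles over the boundary of one of finitely many surfaces. Apply the Finiteness Theorem and Lemma 4. ∎

### Applications

**Corollary 1.** *Let $\beta\in B_n$. The nonsingular pieces of complex plane curve in $D^2\times D^2$ that are braided over the first factor, with boundary $\widehat\beta$, are finite in number up to Luttinger surgery in their complements and deformation.*

*Proof.* We may assume $n\ge2$. After a small perturbation, each piece has simple branch points in distinct fibers. Their number is the exponent sum of $\beta$. Apply the Theorem with $S$ a disk with $n$ marked points. ∎

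By [8], every link cut out of $S^3$ by a complex curve is the closure of a quasipositive braid, so Corollary 1 applies to each such link once a braid has been chosen.

**Corollary 2 (symplectic Parshin–Arakelov theorem).** *Fix $g\ge2$, $h$, and $k$. Up to Luttinger surgery and deformation, only finitely many symplectic 4-manifolds are total spaces of relatively minimal Lefschetz fibrations of genus $g$, over a closed surface of genus $h$, with $k$ singular fibers.* ∎

The case $k=0$ includes all surface bundles over surfaces, with no atoroidal hypothesis. Taking $\Sigma$ to be the union of the exceptional sections, and then blowing down, gives the same conclusion for Lefschetz pencils with irreducible fibers, given genus, and given numbers of base points and singular fibers. By Donaldson [13], pencils exist on every closed symplectic 4-manifold with rational symplectic class.

**Corollary 3.** *A contact 3-manifold supported by a planar open book has finitely many minimal strong symplectic fillings, and hence finitely many Stein fillings, up to Luttinger surgery and deformation.*

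*Proof.* Fix the open book, stabilized so that its page $S$ has $\chi(S)<0$. By Wendl [32], every minimal strong filling deforms to a Lefschetz fibration over the disk which has that open book as its boundary and has homologically nontrivial vanishing cycles.

Capping off all but two boundary components of $S$ gives a homomorphism $\operatorname{Mod}(S)\to\mathbb Z$. The sum of these homomorphisms, over all pairs of components, is at least 1 on each vanishing twist. So the monodromy bounds the number of singular fibers, and the Theorem applies. ∎

**Remark.** The surgeries cannot be omitted from any of the three corollaries, by [7], [24, 29], and [6] respectively.

## 5. Cuspidal plane curves

Call a symplectic curve $C\subset\mathbb{CP}^2$ a *braided cuspidal curve* if it misses a point $p$, and the lines through $p$ meet it positively and transversely, except at finitely many points on distinct lines. At those points it must be modeled on a simple complex tangency, a node, or a cusp. These are the braided curves of Auroux and Katzarkov [4] without negative nodes. They include Moishezon's examples [20], whose infinite families are explained in [3] by Luttinger surgery. Finitely many families of that kind account for all the curves of each degree.

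**Corollary 4.** *For each $d$, there are finitely many braided cuspidal curves of degree $d$, up to Luttinger surgery in their complements and deformation.*

*Proof.* We may assume $d\ge2$. Blow up $p$, and let $\Sigma$ be the union of $C$ and the exceptional section. The pencil becomes a singular fibration whose fiber is a sphere with $d+1$ marked points, and the blown-up Fubini–Study form is compatible with it. A special point $w^2=z^k$ contributes $k$ to the exponent sum $d(d-1)$ of the full twist, so there are at most $d(d-1)$ singular fibers.

Apply the Theorem. The surgeries miss the exceptional section and the deformations keep it symplectic, so it can be blown down throughout. ∎

**Remark.** For nonsingular curves, the symplectic isotopy conjecture predicts one class in each degree, with no surgery at all. By Corollary 4, there are finitely many isotopy classes of degree $d$ provided that each surgery class contains only finitely many. I do not know whether that is so.
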